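\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{note}[thm]{Note}

\newcommand{\ff}{\mathbb{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Matrix Identities in Few Variables and the\\
$d$-Variable Amitsur--Levitzki Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\ff$ be a field of characteristic zero and fix $d\geq2$. By isolating
suitable homogeneous components of matrix evaluations, we prove that the
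least degree of a polynomial identity of $M_n(\ff)$ in $d$ variables is
$(2+o(1))\,n\log_d n$. In particular, the least degree of an identity in two
variables is asymptotic to $2n\log_2 n$.

As consequences, we sharpen the dimension bound in the theorems of Kaplansky
and Posner for algebras with an identity in few variables, and we find the
asymptotic bond dimension at which uniform matrix product states span all
cyclically invariant tensors.
\end{abstract}

\section{Introduction}

Let $\ff$ be a field of characteristic zero. A non-zero element $f$ of the
free algebra $\ff\langle x_1,\dots,x_d\rangle$ is a polynomial identity of an
algebra $A$ if it vanishes on every $d$-tuple of elements of $A$. Matrix
algebras play a special role among the algebras with an identity. By the
theorems of Kaplansky and Posner, a prime algebra with an identity is an
order in a central simple algebra of some degree $n$, and it has the same
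identities as $M_n(\ff)$ (see Chapter 1 of \cite{GZ}). The following
classical theorem \cite{AL} tells how large $n$ can be.

\begin{thm}[Amitsur--Levitzki]\label{thm:AL}
The standard polynomial
$s_{2n}=\sum_{\pi\in S_{2n}}\sgn(\pi)x_{\pi(1)}\cdots x_{\pi(2n)}$ is an
identity of $M_n(\ff)$, and $M_n(\ff)$ has no identity of smaller degree.
\end{thm}

The standard polynomial needs $2n$ variables, and the problem changes when
their number is prescribed. Denote by $m_d(n)$ the least degree of an
identity of $M_n(\ff)$ in $d\geq 2$ variables. Two upper bounds are well
known. The identity of algebraicity $s_n([x,y],[x^2,y],\dots,[x^n,y])$ gives
$m_2(n)\leq n(n+3)/2$. For large $n$ it is better to substitute $2n$ distinct
words of equal length into $s_{2n}$. The resulting monomials are distinct,
so $m_d(n)\leq2n\lceil\log_d2n\rceil$.

In this paper we show that the second construction is asymptotically
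optimal. Logarithms without a subscript are to base $2$.

\begin{thm}[$d$-variable Amitsur--Levitzki Theorem]\label{thm:main}
There is an absolute constant $C$ such that for all $d,n\geq2$,
\[
2n\log_d\frac{n}{(\log n)^{14}}-Cn\;\leq\;m_d(n)\;\leq\;
2n\lceil\log_d2n\rceil .
\]
Hence $m_d(n)=(2+o(1))\,n\log_dn$ as $n\to\infty$, for fixed $d$ and more
generally whenever $\log d=o(\log n)$.
\end{thm}

\begin{r'em}
Bergman \cite{Be} described the identities of $M_n(\ff)$ which are
multilinear in $n$ variables and involve one further variable. His result
shows that $n(n+3)/2$ is optimal among two-variable identities having degree
$n$ in one of the variables. Recently Drensky and Kostadinov \cite{DK} showed
by computer that $m_2(4)\geq13$. Lewin's theorem on block triangular matrices
\cite{Le} makes $m_d(n)$ superadditive in $n$, so this yields
$m_2(n)\geq13\lfloor n/4\rfloor$. We know of no earlier lower bound for
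$m_2(n)$ which grows faster than linearly.
\end{rem}

Our strategy resembles Karasik's proof of the $G$-graded Posner
theorem \cite{Ka}. There the task is to show that one homogeneous component of
a value of a polynomial does not vanish. It is achieved by using central
idempotents of a twisted group algebra, and by passing to a coarser grading in
which the relevant products are still distinct. Our proof has two loosely analogous steps
for the grading of generic matrices by rows. Central idempotents of the
symmetric group algebra supply non-zero components (Lemma \ref{lem:sign}), and
many rows are then identified in a way that keeps one chosen product apart
from its competitors (Lemma \ref{lem:middle}). No theorem of \cite{Ka} is
needed in the proof of Theorem \ref{thm:main}.

Here is where the constant comes from. An entry of a product of $m$ matrices
is a sum over walks of length $m$. We choose about $\sqrt m$ indices, called
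hubs, which account for roughly half of the visits or more, and cut each walk
at the hubs. All pieces shorter than about $\log_dm$ can be produced with a
negligible number of further indices, and so can the very long pieces. Each
remaining piece costs essentially one index, and there are at most about
$(m/2)/\log_dm$ such pieces.

The last section contains applications. One of them is:

\begin{thm}\label{thm:posner}
Fix $d\geq2$. Suppose that a prime $\ff$-algebra $A$ satisfies an identity of
degree $m$ in $d$ variables. Then the central localization of $A$ has
dimension $n^2$ over its center, where $n\leq(1+o(1))\,m/(2\log_dm)$ as
$m\to\infty$. This bound is asymptotically sharp.
\end{thm}

\section{Evaluations in block form}

The goal of this section is to rewrite an evaluation of a noncommutative
polynomial as an evaluation of a commutative one. We read products of
matrices as sums over walks, as in Swan's proof \cite{Sw} of Theorem
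\ref{thm:AL}. The constructions are standard in the theory of weighted
automata \cite{BR}.

\begin{assumption}
Until the end of Section \ref{sec:main}, $f=\sum_wf_ww$ is a non-zero
homogeneous element of $\ff\langle x_1,\dots,x_d\rangle$ of degree $m\geq2$.
Here $w$ runs over the words of length $m$.
\end{assumption}

This is no restriction, since over an infinite field the homogeneous
components of an identity are identities.

\begin{defn}
Let $J$ be a finite set containing an element $0$. We call its elements
\emph{hubs}. A \emph{strand} is a triple $\sigma=(a,u,b)$, where $a,b\in J$
and $u$ is a word with $1\leq|u|\leq m$. Its \emph{length} is $|u|$ and its
\emph{interior length} is $e(\sigma)=|u|-1$.

Let $V_J$ be the vector space with the strands as a basis, and let
$p_{a,u,b}$ be the coordinate functions. Define a polynomial on $V_J$ by
\[
f_J=\sum_wf_w\sum_{r\geq1}\ \sum_{w=u_1\cdots u_r}\
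\sum_{a_1,\dots,a_{r-1}\in J}
p_{0,u_1,a_1}\,p_{a_1,u_2,a_2}\cdots p_{a_{r-1},u_r,0},
\]
where the words $u_i$ are non-empty.
\end{defn}

\begin{note}
The linear part of $f_J$ is $\sum_wf_wp_{0,w,0}\neq0$, so
$1\leq\deg f_J\leq m$. In each monomial of $f_J$ the lengths of the strands
add up to $m$.
\end{note}

\begin{defn}
Let $S$ be a finite set disjoint from $J$, and let $X=(X_1,\dots,X_d)$ be
matrices with rows and columns indexed by $J\cup S$. Define $v_J(X)\in V_J$
by letting its coordinate at $(a,x_{k_1}\cdots x_{k_\ell},b)$ be
\[
\sum_{s_1,\dots,s_{\ell-1}\in S}
(X_{k_1})_{as_1}(X_{k_2})_{s_1s_2}\cdots(X_{k_\ell})_{s_{\ell-1}b}.
\]
Denote by $V_J(k)$ the set of all vectors $v_J(X)$ obtained with $|S|\leq k$.
\end{defn}

\begin{notation}
For $v\in V_J$ we write $v^{[\ell]}$ for the part of $v$ supported on strands
of length $\ell$.

We often describe $X$ by a directed multigraph on $J\cup S$. An edge from $s$
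to $s'$ with label $x_k$ and weight $z$ adds $z$ to $(X_k)_{ss'}$. A
\emph{passage} is a walk of positive length from a hub to a hub whose
intermediate vertices all lie in $S$. Its endpoints and labels form a strand.
Thus $v_J(X)$ is the sum of the strands of all passages of length at most
$m$, each multiplied by the product of the weights of its edges.
\end{notation}

\begin{lem}\label{lem:block}
The following hold.
\begin{enumerate}
\item $f(X)_{00}=f_J(v_J(X))$.
\item $V_J(k)+V_J(k')\subseteq V_J(k+k')$.
\item If $v\in V_J(k)$ and $t\in\ff$, then $tv$ and
$\sum_\ell t^\ell v^{[\ell]}$ belong to $V_J(k)$.
\item If $f$ is an identity of $M_n(\ff)$ and $|J|+k\leq n$, then every
homogeneous component of $f_J$ vanishes on $V_J(k)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), cut each walk from $0$ to $0$ at its visits to $J$. For (2), take
the union of two graphs which have only the hubs in common. For (3), multiply
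by $t$ the rows indexed by $J$, or all the rows, respectively. Under the
hypothesis of (4), $f$ vanishes on all matrices of size at most $n$. So $f_J$
vanishes on $V_J(k)$ by (1), and so do its homogeneous components by (3).
\end{proof}

\section{Non-vanishing homogeneous components}

\subsection{The grading by rows}

Let $Y_k=(y^{(k)}_{ab})$, $1\leq k\leq d$, be generic matrices with rows and
columns indexed by $0,1,\dots,t$. We grade the polynomial ring in their
entries by $\mathbb Z^{t+1}$, recording the degree in the variables of each
row.

\begin{defn}
Let $g\in\ff\langle x_1,\dots,x_d\rangle$ be homogeneous of degree
$\ell\geq2$, and let $\mu$ be a partition of $\ell-1$ with at most $t$ parts.
Denote by $\rho_\mu(g)$ the component of $g(Y)_{00}$ which has degree $1$ in
row $0$ and degree $\mu_i$ in row $i$ for every $i\geq1$.
\end{defn}

A closed walk leaves every index that it enters, so $\rho_\mu(g)$ does not
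depend on $t$.

We write $\lambda'$ for the partition conjugate to $\lambda$, and $S^\lambda$
for the Specht module. We use two standard facts \cite{Ja}:
$S^\lambda\otimes\sgn\cong S^{\lambda'}$, and $S^\mu$ is a submodule of the
permutation module on ordered set partitions of type $\mu$. The use of the
sign character in the next proof is taken from the work of Razmyslov and
Formanek on the Nagata--Higman theorem \cite{Ra,Fo}.

\begin{lem}\label{lem:sign}
Suppose $g\neq0$ is homogeneous of degree $\ell\geq2$. Then there is a
partition $\lambda$ of $\ell-1$ such that $\rho_\lambda(g)\neq0$ and
$\rho_{\lambda'}(g)\neq0$.
\end{lem}

\begin{proof}
Fix a word $x_{k_1}\cdots x_{k_\ell}$ which occurs in $g$. Let $\Pi$ be the
set of $\pi\in S_\ell$ with $\pi(1)=1$ and $\pi(\ell)=\ell$. For
$\pi\in\Pi$, let $c(\pi)$ be the coefficient of
$x_{k_{\pi(1)}}\cdots x_{k_{\pi(\ell)}}$ in $g$, and define
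$\tau_\pi\in S_{\ell-1}$ by
\[
\tau_\pi(\pi(i))=\pi(i+1)-1\qquad(1\leq i\leq\ell-1).
\]
The product $(1\,2\,\cdots\,\ell)\,\tau_\pi$ is the cycle
$(\pi(1)\,\cdots\,\pi(\ell))$. Hence $\tau_\pi$ is even and determines $\pi$.
It follows that
\[
\theta=\sum_{\pi\in\Pi}c(\pi)\tau_\pi\in\ff S_{\ell-1}
\]
is a non-zero combination of even permutations.

The primitive central idempotents of $\ff S_{\ell-1}$ add up to $1$, so one
of them does not annihilate $\theta$. In other words, $\theta$ acts as a
non-zero operator on some $S^\lambda$. As only even permutations occur in
$\theta$, it also acts as a non-zero operator on
$S^\lambda\otimes\sgn\cong S^{\lambda'}$.

Let $\mu$ be either $\lambda$ or $\lambda'$, and take $t=\ell-1$. Then
$\theta$ is non-zero on the permutation module whose basis consists of the
maps $h:\{1,\dots,\ell-1\}\to\{1,\dots,t\}$ with $|h^{-1}(i)|=\mu_i$. So
there are two such maps $h,h'$ for which
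\begin{equation}\label{eq:coefficient}
\sum_{\pi\in\Pi,\ h'\circ\tau_\pi=h}c(\pi)\neq0.
\end{equation}
Put $h(\ell)=h'(0)=0$. For $1\leq i\leq\ell$, let $E_i$ be the matrix unit in
position $(h'(i-1),h(i))$. For $\pi\in S_\ell$, the $(0,0)$ entry of
$E_{\pi(1)}\cdots E_{\pi(\ell)}$ is $1$ if $\pi\in\Pi$ and
$h'\circ\tau_\pi=h$, and is $0$ otherwise.

Now specialize $Y_k$ to $\sum_{i:\,k_i=k}z_iE_i$, with commuting variables
$z_i$. The coefficient of $z_1\cdots z_\ell$ in the resulting value of
$g(Y)_{00}$ is the sum \eqref{eq:coefficient}. The only monomial of
$g(Y)_{00}$ which can contribute to it is
$\prod_iy^{(k_i)}_{h'(i-1),h(i)}$. Therefore this monomial occurs, and
$\rho_\mu(g)\neq0$.
\end{proof}

\subsection{Choice of the hubs}

\begin{prop}\label{prop:hubs}
For every positive integer $K$ there is a set of hubs $J$ such that
\[
|J|\leq\frac mK+1,\qquad \deg f_J\geq\frac{m-K^2}{2},\qquad
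\deg f_{J\cup\{*\}}\leq\deg f_J+K,
\]
where $*$ is a new hub.
\end{prop}

\begin{proof}
Choose $J$ so that the integer $\delta(J)=\deg f_J-K(|J|-1)$ is maximal. This
gives the third inequality. The first holds because
$\delta(J)\geq\delta(\{0\})>0$ and $\deg f_J\leq m$.

For the second, apply Lemma \ref{lem:sign} to $f$ and obtain a partition
$\lambda$ of $m-1$. At least $m-1-K^2$ boxes of $\lambda$ lie either to the
right of column $K$ or below row $K$. So for one of the two choices
$\mu\in\{\lambda,\lambda'\}$ we have
\[
\sum_{i=1}^{j}(\mu_i-K)\geq\frac{m-1-K^2}{2},
\]
where $j$ is the number of parts of $\mu$ which exceed $K$.

Take $J_0=\{0,1,\dots,j\}$. Each coordinate of $v_{J_0}(Y)$ is homogeneous of
degree one in the variables from the rows indexed by $J_0$. Since
$f(Y)_{00}=f_{J_0}(v_{J_0}(Y))$ and $\rho_\mu(f)\neq0$, we get
$\deg f_{J_0}\geq1+\mu_1+\dots+\mu_j$. Hence
$\deg f_J\geq\delta(J)\geq\delta(J_0)\geq(m-K^2)/2$.
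\end{proof}

\begin{notation}\label{not:G}
From now on $K$ and $J$ are as in Proposition \ref{prop:hubs}, and
$r=\deg f_J$. We denote by $\Phi$ the symmetric $r$-linear form on $V_J$ for
which $\Phi(v,\dots,v)$ is the component of degree $r$ of $f_J(v)$.
\end{notation}

\subsection{Producing strands with few indices}

A strand $\sigma$ lies in $V_J(e(\sigma))$, since it can be drawn as a path.
This costs too much for our purpose. We give three cheaper methods, one for
each range of lengths.

\subsubsection{Short strands using trees.}

\begin{lem}\label{lem:short}
Let $L\geq0$ be an integer. Every linear combination of strands of interior
length at most $2L$ lies in $V_J(k)$, where $k=4(d^L-1)|J|$.
\end{lem}

\begin{proof}
Let $S$ consist of symbols $(a,u)^+$ and $(u,b)^-$, where $a,b\in J$ and
$1\leq|u|\leq L$. Then $|S|=2|J|(d+\dots+d^L)\leq k$. When $u$ is empty, we
read these symbols as the hubs $a$ and $b$. For each letter $x$ and each word
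$u$ with $|u|<L$, draw the edges
\[
(a,u)^+\to(a,ux)^+,\qquad(xu,b)^-\to(u,b)^-,
\]
with label $x$ and weight $1$.

For each strand $(a,u,b)$ with $|u|\leq2L+1$, fix one factorization
$u=u'xu''$, where $x$ is a letter and $|u'|,|u''|\leq L$. Draw an edge
$(a,u')^+\to(u'',b)^-$ with label $x$, whose weight is the desired
coefficient of the strand. Every passage contains exactly one edge of this
last kind and is determined by it. So the graph gives the required vector.
\end{proof}

\subsubsection{Long strands using the sign character.}

The next lemma replaces a strand of any length by a vector which needs only
$K$ indices.

\begin{lem}\label{lem:long}
Let $\sigma$ be a strand of length $\ell\geq2$, and suppose that
$q_2,\dots,q_r\in V_J$ satisfy $\Phi(\sigma,q_2,\dots,q_r)\neq0$. Then there
is $v\in V_J(K)$ such that $\Phi(v^{[\ell]},q_2,\dots,q_r)\neq0$.
\end{lem}

\begin{proof}
Put $J'=J\cup\{*\}$. For $p'\in V_{J'}$, let $p\in V_J$ be its part supported
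on strands with both ends in $J$. For $k\geq1$, let $Q_k\in V_J$ be the
vector whose coordinate at $(a,u,b)$ is
\[
\sum_{u=u_0\cdots u_k}p'_{a,u_0,*}\,p'_{*,u_1,*}\cdots
p'_{*,u_{k-1},*}\,p'_{*,u_k,b}.
\]
Grouping the factors between consecutive hubs from $J$ gives
\[
f_{J'}(p')=f_J\Big(p+\sum_{k\geq1}Q_k\Big).
\]
Consider the terms of this polynomial which have degree $r-1$ in $p$, degree
$1$ in the coordinates $p'_{a,u,*}$ with $a\in J$, and total degree $r+k$.
Their sum is $r\,\Phi(Q_k,p,\dots,p)$. It is zero for $k>K$, because
$\deg f_{J'}\leq r+K$. As $Q_k$ does not depend on $p$, we may polarize in
$p$ and obtain, for all $p'$,
\begin{equation}\label{eq:visits}
\Phi(Q_k,q_2,\dots,q_r)=0\qquad(k>K).
\end{equation}

Now let $a$ and $b$ be the two ends of $\sigma$, and set
\[
g=\sum_{|u|=\ell}\Phi\big((a,u,b),q_2,\dots,q_r\big)\,u.
\]
By assumption $g\neq0$. From matrices $Y_1,\dots,Y_d$ indexed by $0,\dots,t$
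we build matrices $X_1,\dots,X_d$ indexed by the disjoint union of $J$ and
$S=\{1,\dots,t\}$. For $s,s'\in S$ put
\[
(X_i)_{as}=(Y_i)_{0s},\qquad(X_i)_{ss'}=(Y_i)_{ss'},\qquad
(X_i)_{sb}=(Y_i)_{s0},
\]
and let all other entries be zero. Write $v(Y)=v_J(X)$. Then
\[
\psi_t(Y)=\Phi\big(v(Y)^{[\ell]},q_2,\dots,q_r\big)
\]
is exactly the part of $g(Y)_{00}$ of degree one in row $0$.

Regard the index $1\in S$ as the hub $*$, and take $p'=v_{J'}(X)$. Then $Q_k$
is the part of $v(Y)$ of degree $k$ in row $1$. Taking the part of total
degree $\ell$ in \eqref{eq:visits}, we see that $\psi_t$ has degree at most
$K$ in row $1$, for every $t$. In other words, $\rho_\mu(g)=0$ whenever
$\mu_1>K$.

Let $\lambda$ be the partition given by Lemma \ref{lem:sign} for $g$. Since
$\rho_{\lambda'}(g)\neq0$, we have $\lambda'_1\leq K$, so $\lambda$ has at
most $K$ parts. Since $\rho_\lambda(g)\neq0$, the polynomial $\psi_K$ is
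non-zero. Choose matrices $Y$ over $\ff$ at which it does not vanish, and
take $v=v(Y)$.
\end{proof}

\subsubsection{Strands of intermediate length using convexity.}

Here several strands will share their vertices. This creates unwanted
passages, which we have to control.

\begin{defn}
Let $\sigma_1,\dots,\sigma_s$ be strands of positive interior length, not
necessarily distinct. A \emph{drawing} of them on $S$ is a labelled directed
multigraph on $J\cup S$ which is the union of edge-disjoint passages
$W_1,\dots,W_s$, where $W_i$ has strand $\sigma_i$.

A \emph{routing} is any partition of the edges of this graph into passages.
It has $s$ members, one for each edge leaving a hub. Its \emph{energy} is the
sum of the squares of their interior lengths.
\end{defn}

We place the passages on straight lines, in the spirit of the constructions
of Behrend and of Ruzsa and Szemer\'edi \cite{Beh,RS}.

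\begin{lem}\label{lem:middle}
Let $P\geq2$ and $H\geq P^2$ be integers, and suppose that
$e_i=e(\sigma_i)$ satisfies $1\leq e_i\leq H$ for $1\leq i\leq s$. Then there
is a drawing of $\sigma_1,\dots,\sigma_s$ with
\[
|S|\leq s+\frac5P\sum_{i=1}^se_i+28P^2H^2,
\]
in which every routing other than $\{W_1,\dots,W_s\}$ has energy greater than
$\sum_ie_i^2$.
\end{lem}

\begin{proof}
For each power of two $E<2H$, consider the strands with $E/2<e_i\leq E$, and
put $B=P^2(P+E)$. Divide these strands into full batches of $PB$ members and
at most one smaller batch. Different batches will use disjoint parts of $S$.

Order the strands of a batch by increasing length, and cut the list into
consecutive groups $1,2,\dots,P$ with at most $B$ members each. If $\sigma_i$
is member number $c$ of group $\alpha$, let the intermediate vertices of
$W_i$ be the lattice points
\[
(y,\ c+\alpha y),\qquad y=\alpha,\ \alpha+1,\ \dots,\ \alpha+e_i-1,
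\]
in this order. Passages in the same group have no common vertex in $S$.

We first count the vertices. The first coordinate lies between $1$ and $P+E$,
and the second between $1$ and $B+P(P+E)=B(1+1/P)$. So a batch uses at most
$(P+E)B(1+1/P)$ vertices. For a full batch this amounts to
\[
(1+E/P)(1+1/P)\leq1+5e_i/P
\]
for each of its members $\sigma_i$. There are at most $\log(4H)\leq H$ values
of $E$, and the sum of their squares is less than $6H^2$. Hence the smaller
batches together use at most
\[
\sum_E2P^2(P+E)^2\leq4P^2\sum_E(P^2+E^2)\leq28P^2H^2
\]
vertices. This proves the bound on $|S|$.

A passage cannot move between batches, so it is enough to study the routings
of one batch. Let $\alpha_i$ be the group of $\sigma_i$, and let
$\beta_i=\alpha_i+e_i-1$. By the ordering of the strands,
\begin{equation}\label{eq:monotone}
\alpha_i<\alpha_k\quad\Longrightarrow\quad\beta_i<\beta_k.
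\end{equation}
In a given routing, let $W_i'$ be the passage which begins with the first
edge of $W_i$. It ends with the last edge of $W_{\pi(i)}$, where $\pi$ is a
permutation of the batch. Every edge inside $S$ raises the first coordinate
by one, so $W'_i$ has interior length $e_i'=\beta_{\pi(i)}-\alpha_i+1$.
Therefore
\[
\sum_i(e_i')^2-\sum_ie_i^2=2\sum_i\alpha_i(\beta_i-\beta_{\pi(i)})
=2\sum_{\alpha=1}^P\ \sum_{i:\,\alpha_i\geq\alpha}(\beta_i-\beta_{\pi(i)}).
\]
By \eqref{eq:monotone}, each inner sum is non-negative, and it is zero only
if $\pi$ preserves $\{i:\alpha_i\geq\alpha\}$. So the energy is greater than
$\sum e_i^2$ unless $\pi$ preserves every group.

Suppose that $\pi$ preserves every group. We prove by descending induction on
$\alpha$ that $W_i'=W_i$ for all $i$ in group $\alpha$. By the induction
hypothesis these $W_i'$ contain no edges of higher groups. So each of their
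steps inside $S$ has the form $(1,\gamma)$, where $\gamma\leq\alpha$ is the
group to which the edge belongs. The sum of all these steps depends only on
the first and last vertices in $S$. As $\pi$ permutes the group, this sum is
the same as for the passages $W_i$, and so it is a multiple of $(1,\alpha)$.
Thus $\gamma=\alpha$ at every step, and $W_i'$ uses only edges of group
$\alpha$. The passages $W_i$ of that group are disjoint in $S$, whence
$W_i'=W_i$.
\end{proof}

\section{The $d$-variable Amitsur--Levitzki theorem}\label{sec:main}

We first combine the three methods into a bound with free parameters.

\begin{thm}\label{thm:parameters}
Suppose $f$ is an identity of $M_n(\ff)$. Then for all integers
$K\geq P\geq2$ and $L\geq0$,
\begin{equation}\label{eq:parameters}
n<\frac{m+K^2}{2(2L+1)}+4d^L\Big(\frac mK+1\Big)+\frac{6m}P+28K^2P^4.
\end{equation}
\end{thm}

\begin{proof}
Take $J$, $r$ and $\Phi$ as in Notation \ref{not:G}. Among all $r$-tuples of
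strands with $\Phi(\sigma_1,\dots,\sigma_r)\neq0$, choose one for which
$\sum_ie(\sigma_i)^2$ is maximal. Write $e_i=e(\sigma_i)$ and
$\ell_i=e_i+1$. By Proposition \ref{prop:hubs},
\begin{equation}\label{eq:half}
\sum_ie_i=m-r\leq\frac{m+K^2}2.
\end{equation}
Call $i$ \emph{short} if $e_i\leq2L$, \emph{intermediate} if
$2L<e_i\leq KP$, and \emph{long} otherwise. Number the strands so that the
intermediate indices are $1,\dots,s$. By \eqref{eq:half},
$s\leq(m+K^2)/(2(2L+1))$, and there are at most $m/(KP)$ long indices.

Put $q_i=\sigma_i$ for short $i$. Apply Lemma \ref{lem:long} to the long
strands, one after another. We get vectors $v_i\in V_J(K)$ such that, with
$q_i=v_i^{[\ell_i]}$ for long $i$,
\begin{equation}\label{eq:nonzero}
\Phi(\sigma_1,\dots,\sigma_s,q_{s+1},\dots,q_r)\neq0.
\end{equation}
Next draw $\sigma_1,\dots,\sigma_s$ as in Lemma \ref{lem:middle}, with
$H=KP$. Give each edge $\varepsilon$ its own weight $z_\varepsilon$, and let
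$v(z)\in V_J$ be the resulting vector. Consider
\[
v=v(z)+\sum_{i\text{ short}}y_i\sigma_i
+\sum_{i\text{ long}}y_i\sum_\ell t_i^\ell v_i^{[\ell]},
\]
where $z_\varepsilon,y_i,t_i\in\ff$ are arbitrary. By Lemmas
\ref{lem:block}, \ref{lem:short} and \ref{lem:middle}, all these vectors lie
in $V_J(k)$ for some $k$ with
\[
|J|+k\leq4d^L|J|+\Big(s+\frac{5m}P+28K^2P^4\Big)+K\cdot\frac m{KP}.
\]
This is at most the right-hand side of \eqref{eq:parameters}.

Assume that \eqref{eq:parameters} fails. Then $|J|+k\leq n$. By Lemma
\ref{lem:block}(4), $\Phi(v,\dots,v)$ is the zero polynomial in the variables
$z_\varepsilon,y_i,t_i$. Its coefficient at the monomial
\[
\prod_\varepsilon z_\varepsilon\ \prod_{i>s}y_i\
\prod_{i\text{ long}}t_i^{\ell_i}
\]
is
\[
r!\sum\Phi(\sigma_1',\dots,\sigma_s',q_{s+1},\dots,q_r),
\]
where the sum runs over the routings of the drawing, and
$\sigma'_1,\dots,\sigma'_s$ are the strands of the routing.

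Each $q_i$ is a combination of strands of interior length $e_i$. So, by the
maximality of $\sum_ie_i^2$, a routing of energy greater than
$e_1^2+\dots+e_s^2$ contributes zero. By Lemma \ref{lem:middle} only the
original routing remains, and its contribution is non-zero by
\eqref{eq:nonzero}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound was explained in the introduction. For the lower bound we may
assume that $n$ exceeds an absolute constant, since the remaining cases are
covered by increasing $C$. Let $f$ be a homogeneous identity of $M_n(\ff)$ of
degree $m$. Then $m\geq2n$ by Theorem \ref{thm:AL}. Put
\[
P=\lceil(\log m)^2\rceil,\qquad K=\big\lfloor(m/P^5)^{1/2}\big\rfloor,\qquad
L=\lfloor\log_d(K/P)\rfloor,\qquad \kappa=2L+1.
\]
As $m$ is large, $K\geq P$, so $L\geq0$. We have $d^L\leq K/P$ and
$K^2P^4\leq m/P$. Hence Theorem \ref{thm:parameters} gives
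\begin{equation}\label{eq:size}
n\leq\frac m{2\kappa}+\frac{43\,m}{(\log m)^2}.
\end{equation}
Moreover, $K^2\geq m/(4P^5)$ and $P\leq2(\log m)^2$, so
\begin{equation}\label{eq:kappa}
\log_d\frac m{(\log m)^{14}}-10\;\leq\;2\log_d\frac KP-1\;\leq\;\kappa
\;\leq\;\log m.
\end{equation}
It follows from \eqref{eq:size} that $2\kappa n\leq m(1+86/\log m)$.
Therefore
\[
m\geq2\kappa n\Big(1-\frac{86}{\log m}\Big)\geq2\kappa n-172n
\geq2n\log_d\frac m{(\log m)^{14}}-192n.
\]
The function $x/(\log x)^{14}$ is increasing for large $x$, so we may replace
$m$ by $n$ on the right.
\end{proof}

Inequalities \eqref{eq:size} and \eqref{eq:kappa} require only that $m$ be
large. Applying them to the homogeneous component of highest degree, we get:

\begin{cor}\label{cor:size}
Fix $d\geq2$. If $M_n(\ff)$ satisfies an identity of degree $m$ in $d$
variables, then $n\leq(1+o(1))\,m/(2\log_dm)$ as $m\to\infty$.
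\end{cor}

\begin{rem}
Together with $m_d(n)\geq2n$, Theorem \ref{thm:main} shows that $m_d(n)$ has
order $n\log_dn$ uniformly in the range $2\leq d\leq n$. It does not give
the exact value: for fixed $d$ the two bounds differ by $O(n\log\log n)$. The
proof uses characteristic zero, both in Lemma \ref{lem:sign} and for
polarization, and we make no claim in positive characteristic.
\end{rem}

\section{Consequences of the $d$-variable Amitsur--Levitzki Theorem}

We begin with the structure theory. Recall that a non-zero semiprime
$\ff$-algebra with an identity has the same identities as $M_n(\ff)$ for some
$n$. Its PI exponent is then $n^2$. If the algebra is prime, $n^2$ is also
the dimension of its central localization over the center (see \cite{GZ}).

\begin{proof}[Proof of Theorem \ref{thm:posner}]
The bound follows from these facts and Corollary \ref{cor:size}. The algebras
$M_n(\ff)$, with their identities of degree $2n\lceil\log_d2n\rceil$, show
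that it is asymptotically sharp.
\end{proof}

\begin{note}
Let $G$ be a finite group. In characteristic zero a $G$-semiprime algebra is
semiprime \cite{CM}. So if one of the $G$-semiprime algebras considered in
\cite{Ka} satisfies an ordinary identity of degree $m$ in $d$ variables, its
exponent is at most $(1+o(1))\,m^2/(2\log_dm)^2$.
\end{note}

Central polynomials in two variables are the main subject of \cite{DK}. They
obey the same lower bound as identities.

\begin{cor}
Fix $d\geq2$. A non-constant polynomial in $d$ variables which takes only
scalar values on $M_n(\ff)$ has degree at least $(2-o(1))\,n\log_dn$.
\end{cor}

\begin{proof}
Call the polynomial $c$. The center of the free algebra is $\ff$, so
$[c,x_i]\neq0$ for some $i$. This commutator is an identity of $M_n(\ff)$.
Hence $\deg c\geq m_d(n)-1$.
\end{proof}

Finally, let $\xi_1,\dots,\xi_d$ be the standard basis of $\ff^d$. A
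\emph{uniform matrix product state} of bond dimension $n$ is a tensor
\[
\sum_{k_1,\dots,k_m}\tr(X_{k_1}\cdots X_{k_m})\,
\xi_{k_1}\otimes\dots\otimes\xi_{k_m}\in(\ff^d)^{\otimes m},
\qquad X_1,\dots,X_d\in M_n(\ff).
\]
Such tensors are invariant under cyclic permutations of the factors. Their
linear span, and its relation to matrix identities, is studied in
\cite{NV,DMS,Se}. Denote by $b_d(m)$ the least $n$ for which they span all
cyclically invariant tensors.

\begin{thm}
For fixed $d\geq2$ we have $b_d(m)=(1+o(1))\,m/(2\log_dm)$ as $m\to\infty$.
\end{thm}

\begin{proof}
By duality, the span is a proper subspace of the cyclically invariant tensors
exactly when $\tr g$ vanishes on $M_n(\ff)$ for some non-zero homogeneous $g$
of degree $m$ which is invariant under rotation of words.

Suppose that such a $g$ exists, and write $g=\sum_ix_ig_i$. The derivative of
$\tr g$ with respect to $x_i$ in the direction $y$ is $m\tr(yg_i)$. So every
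$g_i$ vanishes on $M_n(\ff)$, and one of them is a non-zero polynomial of
degree $m-1$. Corollary \ref{cor:size} now gives the upper bound for
$b_d(m)$.

Conversely, fix $\eta>0$ and let $n\leq(1-\eta)\,m/(2\log_dm)$. Put
$a=\lceil\sqrt{\log m}\,\rceil$ and $k=\lceil(\log_dm)/a\rceil$. There are
$d^{ak}\geq m\geq2n$ words of the form $x_2w_1x_2w_2\cdots x_2w_kx_2$ with
$|w_i|=a$. Their common length is $\ell=k(a+1)+1=(1+o(1))\log_dm$. Choose
$2n$ of them, $u_1,\dots,u_{2n}$. For large $m$ the number $b=m-2n\ell$
exceeds $a$.

Consider the identity $s_{2n}(u_1,\dots,u_{2n})\,x_1^b$ of $M_n(\ff)$. In
each of its monomials, read cyclically, $x_1^b$ is the only maximal run of
$x_1$ which is longer than $a$. So no two of its monomials are rotations of
each other. The sum of all its rotations is therefore a non-zero polynomial
$g$, and $\tr g$ vanishes on $M_n(\ff)$. Hence $b_d(m)>n$.
\end{proof}

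\begin{thebibliography}{99}

\bibitem{AL}
S.~A. Amitsur and J.~Levitzki.
\newblock Minimal identities for algebras.
\newblock {\em Proc. Amer. Math. Soc.}, 1:449--463, 1950.

\bibitem{Beh}
F.~A. Behrend.
\newblock On sets of integers which contain no three terms in arithmetical
progression.
\newblock {\em Proc. Nat. Acad. Sci. U.S.A.}, 32:331--332, 1946.

\bibitem{Be}
G.~M. Bergman.
\newblock Wild automorphisms of free P.I. algebras, and some new identities.
\newblock Preprint, Berkeley, 1981.

\bibitem{BR}
J.~Berstel and C.~Reutenauer.
\newblock {\em Noncommutative rational series with applications}.
\newblock Cambridge University Press, 2011.

\bibitem{CM}
M.~Cohen and S.~Montgomery.
\newblock Group-graded rings, smash products, and group actions.
\newblock {\em Trans. Amer. Math. Soc.}, 282(1):237--258, 1984.

\bibitem{DMS}
C.~De~Lazzari, H.~J. Motwani, and T.~Seynnaeve.
\newblock The linear span of uniform matrix product states.
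\newblock {\em SIGMA}, 18:099, 2022.

\bibitem{DK}
V.~Drensky and B.~Kostadinov.
\newblock Central polynomials of minimal degree for matrices.
\newblock arXiv:2601.07750, 2026.

\bibitem{Fo}
E.~Formanek.
\newblock The Nagata--Higman theorem.
\newblock {\em Acta Appl. Math.}, 21:185--192, 1990.

\bibitem{GZ}
A.~Giambruno and M.~Zaicev.
\newblock {\em Polynomial identities and asymptotic methods}, volume 122 of
{\em Mathematical Surveys and Monographs}.
\newblock American Mathematical Society, 2005.

\bibitem{Ja}
G.~D. James.
\newblock {\em The representation theory of the symmetric groups}, volume 682
of {\em Lecture Notes in Mathematics}.
\newblock Springer, 1978.

\bibitem{Ka}
Y.~Karasik.
\newblock $G$-graded central polynomials and $G$-graded Posner's theorem.
\newblock arXiv preprint, October 2016.

\bibitem{Le}
J.~Lewin.
\newblock A matrix representation for associative algebras. I.
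\newblock {\em Trans. Amer. Math. Soc.}, 188:293--308, 1974.

\bibitem{NV}
M.~Navascu\'es and T.~V\'ertesi.
\newblock Bond dimension witnesses and the structure of homogeneous matrix
product states.
\newblock {\em Quantum}, 2:50, 2018.

\bibitem{Ra}
Yu.~P. Razmyslov.
\newblock Trace identities of full matrix algebras over a field of
characteristic zero.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 38:723--756, 1974.

\bibitem{RS}
I.~Z. Ruzsa and E.~Szemer\'edi.
\newblock Triple systems with no six points carrying three triangles.
\newblock In {\em Combinatorics (Keszthely, 1976), Vol. II}, pages 939--945.
North-Holland, 1978.

\bibitem{Se}
T.~Seynnaeve.
\newblock Matrix product states, geometry, and invariant theory.
\newblock arXiv:2212.13806.

\bibitem{Sw}
R.~G. Swan.
\newblock An application of graph theory to algebra.
\newblock {\em Proc. Amer. Math. Soc.}, 14:367--373, 1963.

\end{thebibliography}

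\end{document}
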